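# The generalized continuum hypothesis does not imply choice locally

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an infinite cardinal $\mathfrak m$, let $\mathsf{CH}(\mathfrak m)$ say that no cardinal lies strictly between $\mathfrak m$ and $2^{\mathfrak m}$. Specker proved in ZF that $\mathsf{CH}(\mathfrak m)$ and $\mathsf{CH}(2^{\mathfrak m})$ together make $2^{\mathfrak m}$ well-orderable. His 1954 paper left open whether $\mathsf{CH}(\mathfrak m)$ alone makes $\mathfrak m$ well-orderable. We show that it does not. The implication can fail for $\mathfrak m=2^{\aleph_0}$, even in the presence of any prescribed amount of dependent choice. No large cardinals are used.

## 1. Introduction

Lindenbaum and Tarski [6] announced, and Sierpiński [11] proved, that the generalized continuum hypothesis implies the axiom of choice. The sharpest local form is due to Specker [13]:
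$$\mathsf{ZF}\vdash\ \mathsf{CH}(\mathfrak m)\wedge\mathsf{CH}(2^{\mathfrak m})\ \longrightarrow\ 2^{\mathfrak m}\text{ is well-orderable}.$$
This left the following question.

> **Specker's problem.** Does ZF prove that $\mathsf{CH}(\mathfrak m)$ implies that $\mathfrak m$ is well-orderable?

**Previous results.** In the models of Solovay [12] and Truss [15], $\mathsf{CH}(\aleph_0)$ holds and $2^{\aleph_0}$ is not well-orderable. So $\mathsf{CH}(\mathfrak m)$ need not well-order $2^{\mathfrak m}$, but in these examples $\mathfrak m$ itself is an aleph. Kanamori and Pincus [5] studied Specker's problem and showed that $\mathsf{CH}(2^{\mathfrak m})$ must fail badly for any counterexample. To my knowledge the problem has remained open.

For his theorem, Specker strengthened Cantor's theorem to $2^{\mathfrak m}\not\le\mathfrak m^2$. Truss [14] asked for the analogue with surjections. Peng and Shen [8] proved that $\omega\times M$ never maps onto $\mathcal P(M)$ for infinite $M$, and Peng, Shen and Wu [9] showed that $M^2$ consistently can. Here we settle the problem from which this line of work arose.

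**New results.** Write $Y\preceq Z$ if $Y$ injects into $Z$, and $Y\approx Z$ if there is a bijection. Put $\mathbb R=2^\omega$.

**Theorem A.** *If ZF is consistent, then so is ZF together with the existence of a set $X$ such that:*

1. *$X$ is not well-orderable;*
2. *$\mathcal P(X)\approx\mathbb R$;*
3. *every set of reals either injects into $X$ or contains a perfect set.*

*In particular, $\mathsf{CH}(|X|)$ holds.*

**Theorem B.** *Let $\mu$ be a regular uncountable cardinal of $L$. Some generic extension of $L$ has an inner model of ZF, with the same cardinals $\le\mu$ as $L$, in which:*

1. *$\mathsf{DC}_{<\mu}$ holds;*
2. *$\mathbb R$ is not well-orderable;*
3. *every $Y\subseteq\mathcal P(\mathbb R)$ satisfies $Y\preceq\mathbb R$ or $Y\approx\mathcal P(\mathbb R)$.*

*In particular, if ZF is consistent, then so is $\mathsf{ZF}+\mathsf{DC}+\mathsf{CH}(2^{\aleph_0})+$ "$\mathbb R$ is not well-orderable".*

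Each theorem answers Specker's problem negatively, and the two proofs are independent. Together with [15], Theorem B shows that neither hypothesis of Specker's theorem can be dropped, already for $\mathfrak m=\aleph_0$. Section 7 explains why $\mathsf{DC}_{<\mu}$ cannot be replaced by choice for all well-ordered families.

**Methods and credit.** For Theorem A we perform the collapse used by Truss [15] over Cohen's basic model and adapt Solovay's perfect set argument. For Theorem B we force two well-founded semilattices. The first indexes the reals. The second indexes the sets of reals, and its joins supply the required injections.

Obtaining least supports together with dependent choice goes back to Pincus [10]; see Holy and Schilhan [2]. Amalgamation of diagrams and copies with prescribed joins also occur in OpenAI's model of the Partition Principle [7]. That model satisfies choice for well-ordered families, so it contains no counterexample to Specker's implication.

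**Conventions.** We force over a countable transitive model of $\mathsf{ZFC}+V=L$, denoted $L$. Relative consistency follows in the usual way. The forcing theorem holds over models of ZF.

$L(a)$ is the least inner model having $a$ as an element. Each of its sets is definable in it from $a$, ordinals, and finitely many members of the transitive closure of $a$. The sets ordinal definable from a parameter have a canonical enumeration by the ordinals, defined uniformly in that parameter.

## 2. Proof of Theorem A

Let $\langle a_i:i<\omega\rangle$ be a generic sequence of Cohen reals over a model $V_0=L[h]$, where $h$ is a set of ordinals. Put $A=\{a_i:i<\omega\}$. We use three standard facts about Cohen's model $V_0(A)$; see [1] and [3, Chapter 5].

* **(C1)** $A$ is not well-orderable in $V_0(A)$.
* **(C2)** For each real $y\in V_0(A)$ there is a least finite $E\subseteq A$ with $y\in V_0[E]$.
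* **(C3)** Every set in $V_0(A)$ is definable there from $A$, a finite $E\subseteq A$, and parameters in $V_0$. Suppose a formula with these parameters holds of distinct $b_1,\dots,b_m\in A\setminus E$. Then, for some $n$, it holds of all $b'_1,\dots,b'_m\in A$ with $b'_j{\restriction}n=b_j{\restriction}n$.

Let $\nu_n=\omega_n^L$ and $P_n=\nu_n^{<\omega}$. Let $G=\langle G_n:n<\omega\rangle$ be generic over $L[\langle a_i\rangle]$ for the finite-support product of the $P_n$. By the product lemma, (C1)–(C3) apply over $L[G]$ and over each $L[G{\restriction}n]$. Define
$$M_n=L[G{\restriction}n](A),\qquad \mathcal R=\bigcup_n(\mathbb R\cap M_n),\qquad N=L(A,\mathcal R),\qquad X=\operatorname{fin}(A)\times\omega,$$
where $\operatorname{fin}(A)$ is the set of finite subsets of $A$.

Each $G{\restriction}n$ is coded by a real of $M_n$, so $M_n\subseteq N\subseteq L[G](A)$. By (C1), $X$ is not well-orderable in $N$.

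The tail $G{\restriction}[n,\omega)$ is generic over $M_n$. Any two tail conditions can be made compatible by a coordinatewise automorphism in $L$, and such automorphisms do not change $\mathcal R$. Hence:

**(H)** Every statement about $N$ with parameters $A$, $\mathcal R$ and members of $M_n$ is decided over $M_n$ by the trivial tail condition.

Every set in $N$ is definable from such parameters for some $n$. It follows that $\mathbb R^N=\mathcal R$.

**Lemma 2.1.** *In $N$, $\mathcal P(X)\approx\mathbb R$.*

*Proof.* Clearly $\mathbb R\preceq\mathcal P(X)$. Let $B\subseteq X$. Call a finite $E\subseteq A$ a *base* for $B$ if for every $(F,i)\in X$ there is $n$ such that:

$(*)$ whenever $f:F\to A$ is the identity on $F\cap E$ and $f(a){\restriction}n=a{\restriction}n$ for all $a\in F$, we have $(F,i)\in B\iff(f[F],i)\in B$.

A base exists by (C3) over $L[G]$. Let $m$ be the least size of a base.

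There are only finitely many bases of size $m$. Otherwise, take a set $D$ of largest size that is contained in infinitely many of them. Then $|D|<m$, and each $a\notin D$ belongs to only finitely many of the bases of size $m$ that contain $D$. So for each finite $F$ some base $E$ has $E\cap F=D\cap F$. This makes $D$ a base, a contradiction.

Let $E$ be the lexicographically first base of size $m$. Record $E$ and the set of all triples
$$\bigl(F\cap E,\ \{a{\restriction}n:a\in F\setminus E\},\ i\bigr)$$
such that $(F,i)\in B$, $(*)$ holds, and the strings $a{\restriction}n$ for $a\in F\cup E$ are distinct.

These data determine $B$: a pair $(F',i)$ lies in $B$ exactly when it yields a recorded triple at some $n$ that separates $F'\cup E$. Coding subsets of $E$ by their positions in $E$, we can code the data canonically by a real. ∎

**Lemma 2.2.** *Let $n<k$, and let $h$ be generic over $M_n$ for $P_n\times\dots\times P_{k-1}$. Suppose $h\in L[G{\restriction}l][E]$ for some $l$ and some finite $E\subseteq A$. Then $(G{\restriction}n,h)$ extends to a generic $G'$ over $L(A)$ for the whole product that yields the same set $\mathcal R$.*

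*Proof.* We may assume $l>k$. In $V'=L[G{\restriction}n][E][h]$, the ordinal $\nu_{l-1}$ is an uncountable cardinal. By the intermediate model theorem, $L[G{\restriction}l][E]$ is an extension of $V'$ by a forcing of size $\nu_{l-1}$ that makes $\nu_{l-1}$ countable.

All such forcings are equivalent to $\operatorname{Col}(\omega,\nu_{l-1})$ [4, Lemma 26.7], and $P_k\times\dots\times P_{l-1}$ is one of them. So $L[G{\restriction}l][E]=V'[h']$ for some $h'$ generic for this product.

Put $G'=(G{\restriction}n,h,h',G{\restriction}[l,\omega))$. It is generic over $L[E]$, and the Cohen reals outside $E$ are generic over $L[E][G']=L[E][G]$. Thus $G'$ is generic over $L[\langle a_i\rangle]\supseteq L(A)$. It gives the same models $M_m$ for $m\ge l$. ∎

**Lemma 2.3.** *In $N$, every $Y\subseteq\mathbb R$ injects into $X$ or contains a perfect set.*

*Proof.* Fix $n$ and a formula $\varphi$ defining membership in $Y$ from $A$, $\mathcal R$ and parameters in $M_n$.

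Suppose first that $Y\subseteq M_n$. For finite $E\subseteq A$, let $i_E$ be the first injection of the reals of $L[G{\restriction}n][E]$ into $\nu_{n+1}$, in that model's canonical well-order. Send $y\in Y$ to $(E,i_E(y))$, with $E$ given by (C2). Since $\nu_{n+1}$ is countable in $N$, this shows $Y\preceq X$.

Otherwise take $y\in Y\cap(M_k\setminus M_n)$, and put $P=P_n\times\dots\times P_{k-1}$. Let $\tau\in M_n$ be a $P$-name for $y$. By (H), some $p\in P$ forces that $\tau$ is a real outside $M_n$ and that the trivial tail condition forces $N\models\varphi(\tau)$.

Consider the tree of finite systems $\langle p_\sigma:\sigma\in2^{\le m}\rangle$ of conditions in $P$, with $p_\emptyset=p$ and $p_{\sigma^\frown i}\le p_\sigma$, ordered by end extension. In $L$ each system has exactly $\nu_{k-1}$ immediate successors, so this tree is isomorphic to $P_{k-1}$. Hence $L[G_{k-1}]$ contains a system $\langle p_\sigma:\sigma\in2^{<\omega}\rangle$ that is generic over $M_n$. By density:

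* for each dense $D\subseteq P$ in $M_n$ there is $m$ with $p_\sigma\in D$ for all $\sigma\in2^m$;
* for infinitely many $m$, the conditions $p_\sigma$ with $\sigma\in2^m$ decide pairwise incompatible initial segments of $\tau$.

The second point uses that $\tau$ is forced to be new.

For each $x\in\mathcal R$, the conditions $p_{x\restriction m}$ therefore generate an $M_n$-generic filter $h_x$. By (C2), Lemma 2.2 applies to $h_x$. The generic $G'$ it provides gives the same $N$, so $\tau^{h_x}\in Y$. The map $x\mapsto\tau^{h_x}$ belongs to $N$ and is a continuous injection of $\mathbb R$ into $Y$. ∎

This proves (1)–(3). If $X\preceq Y\preceq\mathcal P(X)$ in $N$, then Lemmas 2.1 and 2.3 give $Y\preceq X$ or $\mathcal P(X)\preceq Y$. So $\mathsf{CH}(|X|)$ holds by Cantor–Bernstein, and Theorem A is proved. ∎

## 3. Generic frames

We now begin the proof of Theorem B and discard the notation of Section 2. Fix $\mu$. *Small* means well-orderable and of size less than $\mu$. This section describes a general construction, which we will apply over two different ground models.

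### Frames

In a partial order, write ${\downarrow}s=\{t:t\le s\}$ for the principal ideal of $s$.

**Definition 3.1.** A *frame* is a nonempty partial order $K$ in which any two points have a meet, together with the following data for each $s\in K$:

* a *level* $\ell(s)<\mu$, such that $t<s$ implies $\ell(t)<\ell(s)$;
* a *chart* $e_s$, which is an injective function with domain ${\downarrow}s$;
* a *label* $\chi(s)$, which is an arbitrary set.

An *embedding* $j:K\to K'$ is an order isomorphism onto a downward closed subset that preserves levels and labels and satisfies $e_{j(s)}(j(t))=e_s(t)$ for $t\le s$. A *node* is a frame with a largest point, its *top*. The *type* $\operatorname{tp}(s)$ is the node obtained by transporting all the structure of ${\downarrow}s$ along $e_s$.

Two points $s,s'$ have the same type exactly when ${\downarrow}s\cong{\downarrow}s'$. The isomorphism is then unique, namely $e_{s'}^{-1}\circ e_s$. If it fixes a point $t\le s$, it fixes ${\downarrow}t$ pointwise, and we call $s'$ a *copy of $s$ over $t$*.

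Frames are well-founded. So every nonempty subset closed under meets has a least element. In particular, a frame has a least point, and any two points with an upper bound have a join. Embeddings preserve meets and existing joins.

**Gluing.** Let $K_i$ be frames such that any two of them intersect in a common principal ideal, on which their structures agree. Then their union is a frame in which each $K_i$ is downward closed. Indeed, if $s\in K_i$, $t\in K_j$ and $K_i\cap K_j={\downarrow}m$, then the meet of $s$ and $t$ is $(s\wedge m)\wedge(t\wedge m)$. Direct limits of chains of frames are also frames.

### The forcing

Work in a model $M=L(a)$ of ZF in which $\mu$ is regular. Fix a nonempty set $\mathcal K$ of types. A *$\mathcal K$-frame* is a frame all of whose points have types in $\mathcal K$. We assume:

**(K)** Every member of $\mathcal K$ is a $\mathcal K$-frame. Every $\mathcal K$-frame that is a finite union of principal ideals has a non-surjective embedding into a member of $\mathcal K$.

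Fix a set $J$. Assign to each $\mathcal K$-node $K$ a set $R(K)\ni\emptyset$ of partial functions on $K\times J$, called *decorations*. Write $q{\restriction}s$ for the restriction of $q$ to ${\downarrow}s\times J$, and $j(q)$ for its transport along an embedding $j$. We assume:

* **(D1)** If $j:K\to K'$ is an embedding of $\mathcal K$-nodes, then $q\in R(K)\iff j(q)\in R(K')$.
* **(D2)** $R(K)$ is closed under the maps $q\mapsto q{\restriction}s$. If $p,q\in R(K)$ and $p\cup q$ is a function, then $p\cup q\in R(K)$.
* **(D3)** If $s\ne t$, every decoration extends to a decoration $q$ for which $q(s,i)$ and $q(t,i)$ are defined and different for some $i$.

A condition of $\mathbb P(\mathcal K,R)$ consists of a chain $\langle K_\xi:\xi\le\gamma\rangle$ of members of $\mathcal K$ with commuting embeddings, where $\gamma<\mu$, and a decoration of its last node. A stronger condition end-extends the chain and extends the transported decoration.

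Let $G$ be generic over $M$. Its chains form a chain of length $\mu$, whose direct limit is a directed frame. Its decorations have a union $g$. By (D3), different points $s$ have different rows $g(s,\cdot)$. **Replace each point by its row**, and call the resulting frame $S$. We use the same letter for the structure and its underlying set. Thus $g$ is definable from $S$, while the chain is not part of $S$. Put
$$N=L(a,S).$$

Let $g^s$ be the transport of $g{\restriction}s$ along $e_s$. The decorations contained in $g^s$ form a generic filter on $R(\operatorname{tp}(s))$, over any model over which $G$ is generic. This is because any extension of $p{\restriction}s$ within ${\downarrow}s$ can be adjoined to $p$. Each of these decorations is contained in the decoration of some condition in $G$, because densely many conditions contain or contradict it.

When constructing frames in $M$, we identify ${\downarrow}w\subseteq S$ with $\operatorname{tp}(w)\in M$.

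**Lemma 3.2 (extension).** *Let $w\in S$. Let $K\in M$ be a $\mathcal K$-frame that is a finite union of principal ideals, one of which is ${\downarrow}w$. Let $q$ be a function that is a finite union of decorations of these ideals, with $q{\restriction}w\subseteq g$. Then there is an embedding $j:K\to S$ that fixes ${\downarrow}w$ pointwise and has $j(q)\subseteq g$.*

*Proof.* Some condition in $G$ has $w$ in its last node and $q{\restriction}w$ in its decoration. Take any stronger condition, with last node $K'$ and decoration $p$. Glue $K$ to $K'$ along ${\downarrow}w$, keeping them otherwise disjoint. Then $p\cup q$ is a function. Embed the glued frame into a member of $\mathcal K$, append that node to the chain, and decorate it by $p\cup q$. So the conditions that provide $j$ are dense below the chosen condition. ∎

Until the end of this section, formulas are interpreted in $N$ and may use $S$ and members of $M$ as parameters. For $K\in\mathcal K$, $q\in R(K)$ and $s\in K$, write $(K,q)\Vdash\varphi(s)$ if the condition $(\langle K\rangle,q)$ forces $\varphi$ of the image of $s$ in $S$. This relation is definable in $M$.

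**Lemma 3.3 (locality).** *For $s\in S$, $\varphi(s)$ holds if and only if some decoration $q\subseteq g^s$ satisfies $(\operatorname{tp}(s),q)\Vdash\varphi(\mathrm{top})$.*

*Proof.* Consider a condition with last node $K$ and decoration $p$. Deleting the earlier nodes is an isomorphism from the cone below it onto the cone below $(\langle K\rangle,p)$. Corresponding generics give the same $S$ and the same embedding of $K$ into $S$. So whether the condition forces $\varphi(s)$ depends only on $(K,p)$ and $s$. Consequently $\Vdash$ is preserved under embeddings and extensions of decorations. This proves "if".

Conversely, let $(K,p)$ come from a condition in $G$ that forces $\varphi(s)$, and put $q=p{\restriction}s$. If $({\downarrow}s,q)$ does not force $\varphi(s)$, some extension $(K',p')$ of it forces $\neg\varphi(s)$. Glue $K$ and $K'$ along ${\downarrow}s$ and apply (K). Since $p'\supseteq p{\restriction}s$, the union $p\cup p'$ is a decoration. It forces both statements, a contradiction. ∎

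For $t\le y$ in $S$ and a decoration $q\subseteq g^y$, put
$$\Gamma(y,t,q)=\{y'\in S: y'\text{ is a copy of $y$ over $t$ and }q\subseteq g^{y'}\}.$$
Each $s\le y$ is definable from $y$ and the parameter $e_y(s)\in M$. So Lemmas 3.3 and 3.2 give, respectively:

**Continuity.** If $\varphi$ holds of finitely many points of ${\downarrow}y$, then there is a decoration $q\subseteq g^y$ such that $\varphi$ holds of the corresponding points of ${\downarrow}y'$ for every $y'\in\Gamma(y,t,q)$.

**Free copies.** For every $w\ge t$ there is $y'\in\Gamma(y,t,q)$ with $y'\wedge w=t$.

Say that $s\in S$ *supports* $b\in N$ if $b$ is ordinal definable in $N$ from $S$, $s$ and a member of $M$. This relation is definable in $N$ from $a$ and $S$. The supports of $b$ are closed upward. Every $b$ has a support, because $N=L(a,S)$ and $S$ is directed.

**Proposition 3.4.**

1. *If $s$ supports a subset $B$ of a set in $M$, then $B\in L(a,g^s)$.*
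2. *Every set in $N$ has a least support.*
3. *$S$ is not well-orderable in $N$.*

*Proof.* (1) Lemma 3.3 defines $B$ from $g^s$ and the forcing relation of $M$.

(2) It suffices to show that if $s$ and $t$ support $b$, then so does $r=s\wedge t$. Write $b=F(s)=F'(t)$, where $F$ and $F'$ are functions definable from $S$ and parameters in $M$. Fix $u\ge s,t$. For a copy $v$ of $u$, let $s_v$ and $t_v$ be the points corresponding to $s$ and $t$. By continuity, there is $q$ such that
$$F(s_v)=F'(t_v)\quad\text{for all }v\in\Gamma:=\Gamma(u,r,q).$$
We show that $F(s_v)$ is constant on $\Gamma$. Since $u\in\Gamma$ and $r$ supports $\Gamma$, it follows that $r$ supports $b$.

First let $v_0,v_1\in\Gamma$ satisfy $s_{v_0}\wedge s_{v_1}=r$, and take $w\ge v_0,v_1$. For $i=0,1$ form a copy $U_i$ of ${\downarrow}u$ as follows:

* identify its part ${\downarrow}s$ with ${\downarrow}s_{v_i}$;
* for its part ${\downarrow}t\setminus{\downarrow}r$, use new points, the same for both values of $i$;
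* for the rest, use new points, different for the two values of $i$.

Then $U_i\cap{\downarrow}w={\downarrow}s_{v_i}$. Since $s_{v_0}\wedge s_{v_1}=r$, the intersection $U_0\cap U_1$ is the common copy of ${\downarrow}t$. So the three nodes glue to a $\mathcal K$-frame.

Put a copy of $q$ on each $U_i$. These copies agree on $U_0\cap U_1$, and their restrictions to ${\downarrow}w$ are contained in $g$. Lemma 3.2 gives $u_0,u_1\in\Gamma$ with $s_{u_i}=s_{v_i}$ and $t_{u_0}=t_{u_1}$. Hence
$$F(s_{v_0})=F'(t_{u_0})=F'(t_{u_1})=F(s_{v_1}).$$

For arbitrary $v_0,v_1\in\Gamma$, take $w\ge v_0,v_1$ and a free copy $v\in\Gamma$ with $v\wedge w=r$. The case just proved applies to $(v_0,v)$ and to $(v_1,v)$.

(3) If $t$ supports a well-ordering of $S$, it supports every point of $S$. By (K) and density there is $y>t$. By continuity, all members of some $\Gamma(y,t,q)$ satisfy the definition of $y$ from $t$. But this set contains a free copy different from $y$. ∎

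## 4. The first frame

In $L$, let $\mathcal K_0$ be the set of types of small nodes whose charts take values in $\mu$ and whose labels are empty. Let $R_0(K)$ consist of the small partial functions from $K\times\mu$ to $2$.

Any small $\mathcal K_0$-frame can be given a new top. So (K) and (D1)–(D3) hold. The forcing $\mathbb P(\mathcal K_0,R_0)$ is ${<}\mu$-closed: take the direct limit, add a top, and unite the decorations. It has size $\mu$.

Let $V_1$ be a generic extension of $L$ by this forcing. It satisfies ZFC and GCH, and it has the same cardinals and the same small sequences of ordinals as $L$. Call the resulting frame $X$. From now on,
$$M=L(X).$$
In $V_1$, $|X|=\mu$. Since $X$ is the union of an increasing $\mu$-chain of nodes, its small subsets are bounded in any extension of $V_1$ in which $\mu$ is regular.

**Lemma 4.1.**

1. *If $B\in M$ and $|B|^{V_1}\le\lambda$, where $\lambda$ is an infinite cardinal, then $B\preceq X\times\lambda$ in $M$.*
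2. *Let $U$ be a generic extension of $V_1$ in which $\mu$ is regular. Every small sequence in $U$ of members of $M$ lies in $L(X,z)$ for some small sequence of ordinals $z\in U$. In particular, $M$ is closed under small sequences in $V_1$.*

*Proof.* Parameters from $L$ are ordinal definable. Send $b\in M$ to $(x,\gamma)$, where $x$ is its least support and $\gamma$ is its index among the sets ordinal definable in $M$ from $X$ and $x$. This is an injection $M\to X\times\mathrm{Ord}$, definable in $M$ from $X$.

For (1), the ordinals used by members of $B$ have order type less than $\lambda^+$. Compose with the transitive collapse and the $L$-least injection of that order type into $\lambda$.

For (2), let the terms of the sequence have codes $(x_\xi,\gamma_\xi)$, and let $x$ bound the $x_\xi$. The sequence can be recovered from $X$, $x$ and the sequence of pairs of ordinals $(e_x(x_\xi),\gamma_\xi)$. ∎

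For $\alpha<\mu$ define, with cardinals computed in $L$,
$$\kappa_\alpha=\mu^{+(\alpha+1)},\qquad\lambda_\alpha=\kappa_\alpha^+,\qquad D_\alpha=X\times\lambda_\alpha,\qquad W=X\times\mu.$$
Using Gödel's coding of finite tuples of ordinals, put
$$\pi\bigl((x,\xi),(y,\eta)\bigr)=\bigl(x\vee y,\ \langle e_{x\vee y}(x),e_{x\vee y}(y),\xi,\eta\rangle\bigr).$$
For every $\alpha$, this is an injection $D_\alpha\times D_\alpha\to D_\alpha$ in $M$.

Let $Q_\alpha$ be the forcing with small partial functions $q$ on $(\alpha+1)\times D_\alpha\times\mu$ such that $q(\beta,d,i)<\kappa_\beta$. Let $C$ be the forcing with finite partial functions from $W\times\omega$ to $2$. By Lemma 4.1, $M$ and $V_1$ compute these forcings in the same way. We identify their generics with the corresponding total functions.

**Lemma 4.2.** *Let $(H,c)$ be generic for $Q_\alpha\times C$ over $V_1$. In $L(X,H,c)$, the set $X$ is not well-orderable, and there is an injection $\mathcal P(W)\to D_\alpha$. One fixed formula defines this injection from $X,H,c,\alpha$.*

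*Proof.* In $L$, let a decoration in $\widehat R(K)$ have three parts, placed on disjoint sets of coordinates:

* a member of $R_0(K)$;
* a condition as in $Q_\alpha$, with $K$ in place of $X$;
* a condition as in $C$, with $K$ in place of $X$.

Then (D1)–(D3) hold. The forcing $\mathbb P(\mathcal K_0,\widehat R)$ is dense in the iteration that first adds the chain and then forces with the product of these three forcings over its direct limit. Here we use that adding the chain adds no small sequences and that small subsets of the limit are bounded.

By the product lemma, our generic for $\mathbb P(\mathcal K_0,R_0)$ together with $(H,c)$ is therefore generic for $\mathbb P(\mathcal K_0,\widehat R)$ over $L$. The resulting frame $\widehat X$ is obtained by adjoining to each point of $X$ its rows in $H$ and $c$. So $\widehat X$ and $(X,H,c)$ are uniformly definable from each other, and so is the isomorphism $\widehat X\cong X$.

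Apply Proposition 3.4 to $\widehat X$. It shows that $X$ is not well-orderable in $L(X,H,c)$. As in Lemma 4.1, it also gives a uniformly defined injection of this model into $X\times\mathrm{Ord}$.

In $V_1$ we have $\kappa_\alpha^{<\mu}=\kappa_\alpha$. By the $\Delta$-system lemma, $Q_\alpha\times C$ is $\lambda_\alpha$-c.c. It has size $\lambda_\alpha$, so there are at most $\lambda_\alpha^{\kappa_\alpha}=\lambda_\alpha$ nice names for subsets of $W$, and $\lambda_\alpha^+$ is preserved. The ordinals that our injection uses on $\mathcal P(W)$ thus have order type less than $(\lambda_\alpha^+)^L$. Compress them into $\lambda_\alpha$ canonically, as in Lemma 4.1. ∎

## 5. Rich frames

The second frame is built over $M$. Below each point $w$, it will contain many copies of every smaller point $y$, each of which recovers $w$ when joined with $y$.

**Definition 5.1.** A frame is *rich* if every point $w$, of level $\alpha$ say, has the following properties. The chart $e_w$ takes values in $D_\alpha$. The label $\chi(w)$ is the transport along $e_w$ of a function
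$$f_w(t,y,d,i)\in{\downarrow}w\qquad(t<y<w,\ d\in D_\alpha,\ i<\mu)$$
such that:

* **(R1)** $f_w(t,y,d,i)$ is a copy of $y$ over $t$;
* **(R2)** $f_w(t,y,d,i)\vee y=w$;
* **(R3)** $f_w(t,y,d,i)\wedge f_w(t,y,d',i')=t$ whenever $(d,i)\ne(d',i')$.

The requirement on $w$ depends only on $\operatorname{tp}(w)$. In $M$, the types of rich nodes form a set $\mathcal K_1$. It is nonempty, since it contains one-point nodes. The $\mathcal K_1$-frames in $M$ are exactly the rich frames in $M$.

**Lemma 5.2.** *Let $K\in M$ be a rich frame whose levels are all less than $\alpha<\mu$, with $|K|^{V_1}\le\lambda_\alpha$. Then, in $M$, $K$ embeds into a rich node whose top has level $\alpha$.*

*Proof.* Put $K_0=K$. To obtain $K_{n+1}$, glue to $K_n$ a fresh copy of ${\downarrow}y$ along ${\downarrow}t$, one for each tuple $(t,y,d,i)$ with $t<y$ in $K_n$, $d\in D_\alpha$ and $i<\mu$. Tag the new points by $n$ and the tuple, so that no choice is needed. Two copies attached along ${\downarrow}t$ and ${\downarrow}t'$ intersect in ${\downarrow}(t\wedge t')$, so gluing applies.

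Let $K_\omega=\bigcup_nK_n$. Each of its points has the type of a point of $K$. Thus $K_\omega$ is rich, and its levels are less than $\alpha$. Also $|K_\omega|^{V_1}\le\lambda_\alpha$. Add a top $w$ of level $\alpha$. Lemma 4.1(1) provides a chart $e_w$ into $D_\alpha$.

For $t<y$ in $K_\omega$, let $n$ be least with $y\in K_n$. Define $f_w(t,y,d,i)$ to be the top $y'$ of the copy attached for $(t,y,d,i)$ in forming $K_{n+1}$. Properties (R1) and (R3) are immediate.

For (R2), note that $y'$ is maximal in $K_{n+1}$ and that $y\not\le y'$. So $y$ and $y'$ have no common upper bound in $K_{n+1}$. Suppose they have none in $K_m$, where $m>n$. An upper bound in $K_{m+1}$ would lie in a copy attached along some ${\downarrow}t'\subseteq K_m$. Then $y,y'\le t'$, a contradiction. So they have no upper bound in $K_\omega$, and $y\vee y'=w$. ∎

In particular, $\mathcal K_1$ satisfies (K).

For a rich node $K$, a decoration in $R_1(K)$ has two parts:

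* a small partial function $q$ on
$$\{(s,\beta,d,i):s\in K,\ \beta\le\ell(s),\ d\in D_{\ell(s)},\ i<\mu\}$$
with $q(s,\beta,d,i)<\kappa_\beta$;
* a condition in $C$, regarded as attached to the least point of $K$ on a separate set of coordinates.

Embeddings preserve least points, so (D1)–(D3) hold. Separating the second part, we have
$$\mathbb P(\mathcal K_1,R_1)^M\cong\mathbb P'\times C.$$

The forcing $\mathbb P'$ is ${<}\mu$-closed in $V_1$. Indeed, a small decreasing sequence of conditions belongs to $M$ by Lemma 4.1(2). The direct limit of its nodes satisfies the hypotheses of Lemma 5.2 for some $\alpha<\mu$. The union of its decorations is small. Completing the limit to a node therefore gives a lower bound.

## 6. Proof of Theorem B

Let $(G',c)$ be generic for $\mathbb P'\times C$ over $V_1$, and hence over $M$. Let $S$ be the resulting rich frame, with generic decoration $g$. Put
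$$U=V_1[G'][c],\qquad N=L(X,S).$$
Section 3 applies to $N$ with ground model $M$. Since $\mathbb P'$ is ${<}\mu$-closed and $C$ is c.c.c., $U$ has the same cardinals and cofinalities $\le\mu$ as $L$. The least point of $S$ carries $c$, so $c\in N$.

By Lemma 5.2 and density, the levels of $S$ are unbounded in $\mu$. The row of a point of level $\alpha$ contains a surjection $\mu\to\kappa_\alpha$. Since $\lambda_\alpha=\kappa_{\alpha+1}$, we get
$$N\models D_\alpha\approx W\qquad\text{for each }\alpha<\mu.\tag{1}$$

**Lemma 6.1.** *Every small sequence of ordinals in $U$ belongs to $L(X,c)$. Moreover, $N$ is closed under small sequences in $U$, and so $N\models\mathsf{DC}_{<\mu}$.*

*Proof.* The model $V_1[G']$ has the same small sequences of ordinals as $L$. A small sequence of ordinals in $U$ has a $C$-name in $V_1[G']$ specified by a small family of countable antichains and ordinal values. The points of $X$ mentioned in these antichains lie below some $x$. Transporting the specification along $e_x$ gives a small subset of $L$, which therefore belongs to $L$. So the sequence lies in $L(X,c)$.

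By Lemma 4.1(2), $N$ now contains every small sequence in $U$ of members of $M$. Let $\langle b_\xi\rangle\in U$ be a small sequence of members of $N$. Small subsets of $S$ are bounded, so the $b_\xi$ have a common support $s$. In $U$, choose $m_\xi\in M$ and ordinals $\gamma_\xi$ such that $b_\xi$ is the $\gamma_\xi$-th set ordinal definable in $N$ from $S,s,m_\xi$. The sequence $\langle(m_\xi,\gamma_\xi)\rangle$ belongs to $N$, and hence so does $\langle b_\xi\rangle$.

Since $U$ satisfies ZFC, this closure implies $\mathsf{DC}_{<\mu}$ in $N$. ∎

**Lemma 6.2.** *For $s\in S$, put $N_s=L(X,g^s)$. Then $X$ is not well-orderable in $N_s$. Moreover, $N$ contains a family $\langle\iota_s:s\in S\rangle$ of injections*
$$\iota_s:\mathcal P(W)\cap N_s\longrightarrow D_{\ell(s)}.$$

*Proof.* Let $\alpha=\ell(s)$ and $K=\operatorname{tp}(s)$. The underlying set of $K$ is contained in $D_\alpha$. For $\beta\le\alpha$, put
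$$I_\beta=\{(t,d):t\in K,\ \ell(t)\ge\beta,\ d\in D_{\ell(t)}\}.$$
The map $\pi$ injects $I_\beta$ into $D_\alpha$, and $d\mapsto(\mathrm{top},d)$ injects $D_\alpha$ into $I_\beta$. The explicit form of the Cantor–Bernstein theorem gives bijections $I_\beta\to D_\alpha$, defined in $M$ uniformly from $X,K,\beta$.

Reindexing by these bijections is an isomorphism $R_1(K)\cong Q_\alpha\times C$. It carries $g^s$ to a pair $(H_s,c)$ that is generic over $V_1$. We have $N_s=L(X,H_s,c)$, and the map $s\mapsto H_s$ is definable in $N$. Now apply Lemma 4.2. Because the defining formula there is fixed, the whole family of injections belongs to $N$. ∎

**Lemma 6.3.** *In $N$, $\mathbb R\approx W$, and $\mathbb R$ is not well-orderable.*

*Proof.* The Cohen reals given by $c$ show that $W\preceq\mathbb R$. For the converse, fix $s\in S$ and $x\in X$. By Lemma 6.1, every real lies in $L(X,c)\subseteq N_s$. Identify reals with subsets of $\{x\}\times\omega\subseteq W$. Then Lemma 6.2 and (1) give $\mathbb R\preceq D_{\ell(s)}\approx W$.

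A well-ordering of $\mathbb R$ would give one of $X$. As a subset of $X\times X\in M$, that well-ordering would belong to some $N_s$ by Proposition 3.4(1). This contradicts Lemma 6.2. ∎

For the rest of the proof we work in $N$. Put
$$Z=\{(s,d):s\in S,\ d\in D_{\ell(s)}\}.$$
By Proposition 3.4, each $B\subseteq W$ has a least support $s$ and belongs to $N_s$. The map $B\mapsto(s,\iota_s(B))$ is injective, so
$$\mathcal P(W)\preceq Z.\tag{2}$$

**Lemma 6.4.** *Every $Y\subseteq Z$ satisfies $Y\preceq W$ or $Z\preceq Y$.*

*Proof.* Let $t$ support $Y$. If $s\le t$ for every $(s,d)\in Y$, then by (1)
$$Y\subseteq{\downarrow}t\times D_{\ell(t)}\preceq D_{\ell(t)}\times D_{\ell(t)}\preceq D_{\ell(t)}\approx W.$$

Otherwise fix $(s,d_0)\in Y$ with $s\not\le t$, and put $y=s\vee t>t$. By continuity, there is a decoration $q\subseteq g^y$ such that $(s',d_0)\in Y$ for every $y'\in\Gamma:=\Gamma(y,t,q)$, where $s'\le y'$ is the point corresponding to $s$. Since $y'=s'\vee t$, the map $y'\mapsto(s',d_0)$ is injective. Thus
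$$\Gamma\preceq Y.$$

Let $Z'=\{(w,d)\in Z:w>y\}$. We claim that for each $(w,d)\in Z'$, one of the points
$$y_i=f_w(t,y,d,i)\qquad(i<\mu)$$
belongs to $\Gamma$.

To see this, regard $q$ as a decoration of ${\downarrow}y$, and let $p$ be any decoration of ${\downarrow}w$ that extends $q{\restriction}t$. By (R3), the sets ${\downarrow}y_i\setminus{\downarrow}t$ are pairwise disjoint. Since $p$ is small, one of them contains no point mentioned by $p$. By (R1) we can transport $q$ to that ${\downarrow}y_i$, fixing ${\downarrow}t$, and the result is compatible with $p$. So the decorations that contain such a transported copy of $q$ are dense below $q{\restriction}t$. After transport along $e_w$, this dense set belongs to $M$. Since $q{\restriction}t\subseteq g$ and $g^w$ is generic, the claim follows.

Define $h(w,d)=f_w(t,y,d,i)$ for the least $i$ that puts this point in $\Gamma$. By (R2), we recover $w$ as $h(w,d)\vee y$. For fixed $w$, (R3) shows that different values of $d$ give different points, since all these points are strictly above $t$. Hence $h$ is injective, and
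$$Z'\preceq\Gamma.$$

Finally, fix $u>y$. The map
$$(v,d)\longmapsto\bigl(v\vee u,\ \pi(e_{v\vee u}(v),d)\bigr)$$
is an injection $Z\to Z'$. Altogether, $Z\preceq Z'\preceq\Gamma\preceq Y$. ∎

By (2), Lemma 6.4 and Cantor–Bernstein, every $Y\subseteq\mathcal P(W)$ satisfies $Y\preceq W$ or $Y\approx\mathcal P(W)$. Lemma 6.3 transfers this statement to $\mathbb R$ and shows that $\mathbb R$ is not well-orderable. Lemma 6.1 gives $\mathsf{DC}_{<\mu}$, which is $\mathsf{DC}$ when $\mu=\omega_1$. This proves Theorem B. ∎

## 7. The limit on choice

Let $\kappa=\aleph(\mathfrak m)$ be the least ordinal that does not inject into a set of size $\mathfrak m$. The classical argument shows that $\mathsf{CH}(\mathfrak m)$ does well-order $2^{\mathfrak m}$ if choice holds for families indexed by $\kappa$.

Indeed, $\mathsf{CH}(\mathfrak m)$ implies $\mathfrak m=2\mathfrak m=\mathfrak m^2$ [13]. Fix a set of size $\mathfrak m$, and choose for each $\alpha<\kappa$ a reflexive well-ordering of type $\alpha$ of one of its subsets. This gives $\kappa\le2^{\mathfrak m^2}=2^{\mathfrak m}$. Hence $\mathfrak m<\mathfrak m+\kappa\le2^{\mathfrak m}$, and so
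$$\mathfrak m+\kappa=2^{\mathfrak m}=2^{\mathfrak m}\cdot2^{\mathfrak m}.$$
By Cantor's theorem, the part of size $\mathfrak m$ misses some row of this product. That row injects into $\kappa$, so $2^{\mathfrak m}\le\kappa$.

Thus choice for all well-ordered families restores Specker's implication. By Theorem B, dependent choice up to a prescribed length does not.
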